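\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Frob}{Frob}

\title{A shuffle theorem for the Weyl groups of types $B$ and $D$}
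\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Shuffle Theorem expresses the bigraded character of the diagonal coinvariant ring of $S_n$ as a sum over labeled lattice paths. For a Weyl group of rank $n$ and Coxeter number $h$, the corresponding module is Gordon's quotient, of dimension $(h+1)^n$. We prove a positive lattice path formula for its bigraded character in types $B$, $C$ and $D$, and we give an explicit basis. We also prove that in type $B$ the sign component of the full diagonal coinvariant ring has dimension $\binom{2n}{n}$, as conjectured by Stump. This yields a combinatorial formula for the $q,t$-Catalan numbers of type $B$. The same conjecture turns out to be false for $D_5$.
\end{abstract}

\section{Introduction}

Let $R=\C[x_1,\dots,x_n,y_1,\dots,y_n]$. A finite reflection group $W$ of $\mathbb R^n$ acts on both sets of variables at once. Its \emph{diagonal coinvariant ring} $DR_W$ is the quotient of $R$ by the ideal generated by the invariants without constant term. We record the degree in $x$ by $q$ and the degree in $y$ by $t$.

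For $W=S_n$, Haiman \cite{Hai02} showed that this ring has dimension $(n+1)^{n-1}$ and Frobenius characteristic $\nabla e_n$. The \emph{Shuffle Theorem}, conjectured in \cite{HHLRU} and proved by Carlsson and Mellit \cite{CM}, writes $\nabla e_n$ as a sum over labeled Dyck paths weighted by area and dinv. The Delta Conjecture of Haglund, Remmel and Wilson \cite{HRW} and the valley version of its extension, due to Qiu and Wilson \cite{QW}, generalize this formula. They too are now theorems \cite{DM,BHMPS,BGLQZ}.

All of these results concern the symmetric group. Haiman \cite{Hai94} considered the other Weyl groups from the start. He found that $DR_W$ can have dimension larger than $(h+1)^n$, for example when $W=B_4$, and he conjectured that it has a natural quotient of exactly that dimension. Gordon \cite{Gor} constructed this quotient $G_W$ and computed its character at $t=1/q$. To our knowledge, no formula for its bigraded character has been proved in any other family of unbounded rank. We give one for the remaining classical types. (Types $B$ and $C$ have the same Weyl group.)

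\begin{theorem}\label{main}
Let $W$ be $B_n$ with $n\ge1$, or $D_n$ with $n\geq 3$. Then
\begin{equation}\label{eq:main}
\Frob(G_W;q,t)=\sum_{P} q^{\area^+(P)}\,t^{\area^-(P)}\,(qt)^{\dinv(P)}
\prod_{a_r\text{ even}}X_{\ell_r}\prod_{a_r\text{ odd}}Y_{\ell_r},
\end{equation}
where $P=(a,\ell)$ runs over the labeled lattice paths in the $h\times n$ rectangle.
\end{theorem}

The notation is defined in Sections 2 and 3. The statistics $\area^\pm$ measure the path on the two sides of a diagonal, and dinv is close to the usual statistic.

Stump \cite{Stu} defined the $q,t$-Catalan number of $W$ as the Hilbert series of the sign component of the \emph{full} ring $DR_W$. He conjectured that the dimension of this component is the Catalan number of $W$. We prove this in type $B$ and disprove it in type $D$.

\begin{theorem}\label{catalan}
The sign component of $DR_{B_n}$ has dimension $\binom{2n}{n}$. Its Hilbert series is
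\begin{equation}\label{eq:cat}
\sum_a q^{\area^+(a)}\,t^{\area^-(a)}\,(qt)^{\#\{r<r'\,:\ a_r-a_{r'}\in\{0,2\}\}},
\end{equation}
summed over the sequences of $n$ odd integers with $a_1\le1$, $a_n\ge-1$ and $a_{r+1}\le a_r+2$.
\end{theorem}

\begin{theorem}\label{D5}
The sign component of $DR_{D_5}$ has dimension at least $184$, whereas the Catalan number of $D_5$ is $182$.
\end{theorem}

The closest earlier work is that of Oblomkov \cite{Obl}. He proposes a model for the $q,t$-Fuss--Catalan numbers of type $B$, a sum over lattice paths in the $n\times mn$ rectangle with a diagonal inversion statistic and two area statistics. He proves it in ranks one and two and checks further small ranks. Formula \eqref{eq:cat} is a sum of this kind with $m=1$, and we claim no priority for its shape.

Our proofs use neither Hilbert schemes nor Macdonald polynomials, but they borrow several ideas. The weight bases of Section 3 come from Dunkl--Opdam \cite{DO} and Griffeth \cite{Gri}. The lattice of Section 4 is an algebraic stand-in for the equivariant homology that realizes these Cherednik algebras as Coulomb branches \cite{KN,Web}; see \cite{GSV} for finite-dimensional modules in type $A$. Its triangular basis follows the nil-Hecke calculus of Kostant--Kumar \cite{KK} and Webster's description of Coulomb branches by paths in hyperplane arrangements \cite{Web2}. Filtering by leading monomials, as in Section 5, was used in type $A$ by Carlsson and Oblomkov \cite{CO}.

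Section 2 recalls the definition of $G_W$, and Section 3 builds the underlying Cherednik module from parking functions. Sections 4 and 5 bound its filtration from above and from below, which proves Theorem \ref{main}. Section 6 proves Theorems \ref{catalan} and \ref{D5}. Section 7 records two consequences and some open problems.

\section{Background}

Throughout, either $\eps=1$ and $W=B_n$, or $\eps=0$ and $W=D_n$ with $n\ge3$. We set
\[
h=2(n-1+\eps),\qquad c=\frac{h+1}{h},\qquad d=\eps c .
\]
The group $B_n$ is generated by the transpositions $s_{ij}$ and the sign changes $\zeta_i$. We write $s_i=s_{i,i+1}$.

The \emph{Frobenius characteristic} of a $B_n$-module is a symmetric function in two alphabets $X$ and $Y$. Let $\alpha,\alpha'$ be weak compositions with $|\alpha|+|\alpha'|=n$. The coefficient of $X^\alpha Y^{\alpha'}$ is the dimension of the space of vectors that are fixed by $S_\alpha\times S_{\alpha'}$, fixed by $\zeta_i$ for $i\le|\alpha|$, and negated by $\zeta_i$ for $i>|\alpha|$. The irreducible modules correspond to the products $s_\lambda(X)s_\mu(Y)$, and the sign character $\det$ corresponds to $s_{1^n}(Y)$.

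Let $H$ be the algebra generated by $B_n$, commuting elements $x_i$ and commuting elements $y_i$. The group conjugates the $x_i$ and the $y_i$ by signed permutations, and
\begin{equation}\label{eq:H}
[y_i,x_j]=c(1-\zeta_i\zeta_j)s_{ij}\quad(i\neq j),\qquad
[y_i,x_i]=1-2d\zeta_i-c\sum_{j\ne i}(1+\zeta_i\zeta_j)s_{ij}.
\end{equation}
The subalgebra $H_W$ generated by $W$, the $x_i$ and the $y_i$ is the \emph{rational Cherednik algebra} of $W$ with constant parameter $c$. Let $H_{\le k}$ be the span of the products having at most $k$ factors $x_i,y_i$. The Poincar\'e--Birkhoff--Witt theorem \cite{EG} says that $\gr H=R\rtimes B_n$.

Every $H_W$-module generated by a nonzero $W$-invariant vector that is killed by the $y_i$ has the same simple quotient, which we call $L$.

\begin{theorem}[Gordon \cite{Gor}; see also \cite{BEG}]\label{gordon}
The module $L$ has dimension $(h+1)^n$ and contains the sign character of $W$ exactly once.
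\end{theorem}

Let $\delta$ span that copy of the sign character. Proposition \ref{model} will show that $L$ extends to an $H$-module with $\zeta_i\delta=(-1)^\eps\delta$. Put
\[
F_k=H_{\le k}\,\delta ,
\]
which is also the filtration generated by $\delta$ under $H_W$. Then $\gr L$ is a cyclic $R$-module, and \emph{Gordon's quotient} $G_W$ is $R$ modulo the annihilator of $\gr L$. It is a bigraded quotient of $DR_W$. In both types it is a $B_n$-module, and it differs from $\gr L$ by the character of $\delta$.

We shall work with the elements
\[
z_i=y_ix_i+c\sum_{j<i}(1+\zeta_i\zeta_j)s_{ij}+d\zeta_i-\tfrac12,\qquad
\Phi=x_ns_{n-1}\cdots s_1,\qquad \Psi=y_1s_1\cdots s_{n-1}.
\]
The $z_i$ and the $\zeta_j$ all commute \cite{DO}. The space $H_{\le k}$ is spanned by products of elements of $B_n$ and at most $k$ factors $\Phi,\Psi$. The commutators of $z_1+\dots+z_n$ with $x_i$ and $y_i$ are $x_i$ and $-y_i$, and this element kills $\delta$. Hence an eigenvector of $z_1+\dots+z_n$ in $F_k\setminus F_{k-1}$ with eigenvalue $m$ gives an element of $G_W$ of bidegree $\big(\frac{k+m}2,\frac{k-m}2\big)$.

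\section{Parking functions of types $B$ and $D$}

\subsection{Labeled paths}

A \emph{path} is a sequence $a\in\Z^n$ with
\[
a_1\le\eps,\qquad a_n\ge-\eps,\qquad a_{r+1}\le a_r+2 .
\]
We call $a_r$ the \emph{level} of row $r$. Placing the $r$th north step at abscissa $2(r-1)+\eps-a_r$ identifies these sequences with the lattice paths from $(0,0)$ to $(h,n)$.

A \emph{labeled path} $P=(a,\ell)$ has positive integer labels $\ell_1,\dots,\ell_n$ that increase strictly up each column. That is, $\ell_r<\ell_{r+1}$ whenever $a_{r+1}=a_r+2$. It is a \emph{parking function} if $\ell$ is a permutation. A parking function is determined by the column of each label, so there are $(h+1)^n$ of them. We set
\[
\area^\pm(P)=\sum_r\max(\pm a_r,0),
\]
and we let $\dinv(P)$ be the number of pairs $r<r'$ such that
\[
a_r=a_{r'}\text{ and }\ell_r<\ell_{r'},\qquad\text{or}\qquad a_r=a_{r'}+1,\qquad\text{or}\qquad a_r=a_{r'}+2\text{ and }\ell_r>\ell_{r'} .
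\]
Finally, put $D(P)=\sum_r|a_r|+2\dinv(P)$, and let $N_k$ be the number of parking functions with $D(P)\le k$.

For example, the $25$ parking functions of type $B_2$ give
\[
1+2(q+t)+(2q^2+3qt+2t^2)+2(q^3+q^2t+qt^2+t^3)+(q^4+q^3t+q^2t^2+qt^3+t^4),
\]
which is the Hilbert series of $DR_{B_2}$.

\subsection{States, roots and barriers}

A \emph{state} is any pair $w=(a,\ell)$ with $a\in\Z^n$ and $\ell$ a permutation; no inequalities are imposed. We define $\dinv(w)$ and $D(w)$ as above. The state $s_iw$ is obtained by interchanging the labels $i$ and $i+1$. The state $\rho w$ is obtained by raising the level of the label $1$ by one, renaming that label $n$, and lowering all other labels by one. The states $s_iw$ and $\rho^{\pm1}w$ are the \emph{neighbors} of $w$.

We attach to $w$ the vector $u(w)\in\mathbb R^n$ with
\[
u_r=a_r+\frac{n+1-2\ell_r}{2n}.
\]
Then $\dinv(w)$ counts the pairs $r<r'$ with $0<u_r-u_{r'}<2$. Moreover $w$ is a parking function exactly when
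\begin{equation}\label{eq:region}
u_1<\eps+\tfrac12,\qquad u_n>-\eps-\tfrac12,\qquad u_{r+1}<u_r+2 .
\end{equation}

Let $\xi_1,\dots,\xi_n$ be indeterminates. The \emph{roots} are the polynomials
\[
\beta=k+\xi_r-\xi_{r'}\qquad(r\ne r',\ k\text{ even}),
\]
and their zero sets are the \emph{walls}. The \emph{barriers} are the polynomials
\[
\beta-2c\quad(\beta\text{ a root}),\qquad\qquad k+\tfrac12-d\pm\xi_r\quad(k\equiv\eps \bmod 2).
\]
No barrier is proportional to a root. Let $S$ be the ring obtained from $\C[\xi]$ by inverting the roots.

We evaluate roots and barriers at \emph{points} $p=(\xi,\tau)\in\mathbb R^{n+1}$ by replacing $(c,d)$ with $(\tau c,\tau d)$. The points that matter most are
\[
p_w=(-u(w),0)\qquad\text{and}\qquad p^*=(\xi^*,1),\quad\text{where }\xi^*_r=\frac{2r-n-1}{h}.
\]
We write $\chi(w)$ for $\chi(p_w)$; this is never zero. Since $0<|\xi_r^*-\xi_{r'}^*|\le1$ for $r\neq r'$, no root vanishes at $p^*$. At $p^*$ the three kinds of barriers take the values
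\begin{equation}\label{eq:values}
k-2+\frac{2(r-r'-1)}h,\qquad k-\eps+\frac{2(r-1)}h,\qquad k-\eps+\frac{2(n-r)}h .
\end{equation}
The first is nonnegative exactly when $r>r'$ and $k\ge2$, or $r<r'$ and $k\ge4$. The other two are nonnegative exactly when $k\ge\eps$. Exactly $n+1$ barriers vanish at $p^*$, namely
\[
2+\xi_{r+1}-\xi_r-2c\quad(1\le r<n),\qquad \eps+\tfrac12-d+\xi_1,\qquad \eps+\tfrac12-d-\xi_n .
\]
We call these \emph{critical}. By \eqref{eq:region}, \emph{a state is a parking function if and only if every critical barrier is positive at it.}

\subsection{A model for $L$}

If the label $i$ lies in row $r$ of $w$, put $z_i(w)=\xi_r+a_r$ and $\zeta_i(w)=(-1)^{a_r+\eps}$. Put also
\[
A_i=\frac{c(1+\zeta_i\zeta_{i+1})}{z_i-z_{i+1}},\qquad
(\theta^+,\theta^-)=\begin{cases}(z_1+\frac12-d,\ 1)&\text{if }\zeta_1=1,\\ (1,\ z_1+\frac12+d)&\text{if }\zeta_1=-1.\end{cases}
\]
Let $\cV$ be the free $S$-module with a basis $v_w$ indexed by the states.

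\begin{lemma}\label{generic}
There is an $S$-linear action of $H$ on $\cV$ in which $z_i$ and $\zeta_i$ multiply $v_w$ by $z_i(w)$ and $\zeta_i(w)$, and
\begin{equation}\label{eq:action}
s_iv_w=v_{s_iw}+A_i(w)(v_{s_iw}-v_w),\qquad \Phi v_w=\theta^+(w)v_{\rho w},\qquad \Psi v_{\rho w}=\theta^-(w)v_w .
\end{equation}
\end{lemma}

This is the usual intertwiner construction, and Appendix A gives the details. Since $A_i(s_iw)=-A_i(w)$, we have
\begin{equation}\label{eq:anti}
s_i(v_w-v_{s_iw})=-(v_w-v_{s_iw}).
\end{equation}

\begin{lemma}\label{step}
Let $w'$ be a neighbor of $w$, and apply the corresponding generator $s_i$, $\Phi$ or $\Psi$ to $v_w$. Up to a unit of $S$, the coefficient of $v_{w'}$ is the product of the barriers that are positive at $w$ and negative at $w'$.
\end{lemma}

\begin{proof}
Let $w'=s_iw$. If $\zeta_i(w)\ne\zeta_{i+1}(w)$, no barrier changes sign and the coefficient is $1$. Otherwise $\beta=z_{i+1}(w)-z_i(w)$ is a root, with values $1/n$ at $w$ and $-1/n$ at $w'$. The only barrier passing from positive to negative is $\beta-2c$, and the coefficient is $(\beta-2c)/\beta$.

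Next, $u(\rho w)=u(w)+\frac1n(1,\dots,1)$, and only the row with label $1$ passes a half-integer. So exactly one barrier changes sign between $w$ and $\rho w$. If $\zeta_1(w)=1$, it is $\theta^+(w)$, and it is negative at $\rho w$. If $\zeta_1(w)=-1$, it is $-\theta^-(w)$, and it is negative at $w$.
\end{proof}

Setting $\xi=\xi^*$ gives a map of $H$-modules $\ev:\cV\to\bigoplus_w\C v_w$.

\begin{proposition}\label{model}
The span of the vectors $v_w$ indexed by parking functions is an $H$-submodule of $\bigoplus_w\C v_w$. As an $H_W$-module it is isomorphic to $L$, and
\[
\delta=\sum_{\ell\in S_n}\sgn(\ell)\,v_{(0,\ell)}.
\]
If two neighbors are both parking functions, the coefficient in Lemma \ref{step} is nonzero at $\xi^*$.
\end{proposition}

\begin{proof}
By Lemma \ref{step}, the coefficient of a step that starts at a parking function vanishes at $\xi^*$ exactly when some critical barrier becomes negative. This proves the first and last claims.

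On $v_w$ the element $z_1+\dots+z_n$ acts by $\sum a_r$. This sum is smallest for the parking function $w_0$ with $a_r=2(r-n)-\eps$ and $\ell_r=r$. Hence every $y_i$ kills $v_{w_0}$. Also $\zeta_i(w_0)=1$, and $A_i(w_0)=-1$ at $\xi^*$, so $v_{w_0}$ is $B_n$-invariant. Therefore $L$ is a subquotient of our module, and by Theorem \ref{gordon} the dimensions agree. The formula for $\delta$ follows from \eqref{eq:anti}.
\end{proof}

\section{The inequality $\dim F_k\le N_k$}

We construct a filtered $H$-stable lattice in $\cV$, together with a triangular basis whose elements have degrees $D(w)$. We write $b(w)$ for the coefficient of $v_w$ in $b\in\cV$.

\subsection{The lattice}

For a polynomial $P$ in the $z_i$ and $\zeta_i$, put $\langle b,P\rangle=\sum_wb(w)P(z(w),\zeta(w))$. For a point $p$, let $e_p(w)$ be the product of the barriers $\chi$ with $\chi(w)<0\le\chi(p)$, viewed as a polynomial in $\xi$. Define
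\[
\cN=\{b\in\cV:\ \langle b,P\rangle\in\C[\xi]\text{ for all }P\},\qquad
\cB(p)=\{b\in\cN:\ b(w)\in e_p(w)S\text{ for all }w\}.
\]
We abbreviate $\cB=\cB(p^*)$ and $e(w)=e_{p^*}(w)$. Note that $e(w)$ vanishes at $\xi^*$ exactly when $w$ is not a parking function.

The degree of a rational function is the degree of its numerator minus that of its denominator. For $f\in S$ set
\[
\deg(fv_w)=2\deg f+n(n-1)+\eps n-\#\{i:\zeta_i(w)=-1\}.
\]
The degree of a sum of such terms is the largest of their degrees. Let $\cB_k=\{b\in\cB:\deg b\le k\}$.

\begin{lemma}\label{stable}
We have $H_{\le j}\,\cB_k\subseteq\cB_{j+k}$.
\end{lemma}

\begin{proof}
The adjoint of $s_i$ under the pairing is $P\mapsto P'+A_i(P'-P)$, where $P'$ is $P$ with the indices $i$ and $i+1$ interchanged. This operator preserves polynomials. So do the adjoints of $\zeta_i$, $\Phi$ and $\Psi$, and hence $\cN$ is $H$-stable. The divisibility conditions are preserved by Lemma \ref{step}. Finally, \eqref{eq:action} shows that $B_n$ does not raise degrees, while $\Phi$ and $\Psi$ raise them by at most one.
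\end{proof}

Let $\sigma_\beta$ be the reflection in the wall $\beta=0$. These reflections generate an affine Weyl group, which permutes the roots, the barriers and the points $p_w$. It therefore acts on states. This action commutes with $s_i$ and $\rho$, preserves $\sum a_r$, and satisfies
\[
z_i(\sigma_\beta w)=\sigma_\beta(z_i(w)),\qquad \zeta_i(\sigma_\beta w)=\zeta_i(w).
\]
So the formula $\sigma_\beta(fv_w)=\sigma_\beta(f)v_{\sigma_\beta w}$ defines an operator on $\cV$ that commutes with $H$.

Let $\len(w)$ be the number of walls that separate $p_w$ from $p^*$, and let $\Delta(w)$ be the product of one root for each of these walls. As in any reflection group, $\len(\sigma_\beta w)>\len(w)$ unless the wall of $\beta$ is one of them.

\begin{lemma}\label{lead}
\textup{(a)} The element $\big(e(w)/\Delta(w)\big)v_w$ has degree $D(w)$.

\textup{(b)} If $w$ has maximal length in the support of $b\in\cB$, then $b(w)\in\C[\xi]\cdot e(w)/\Delta(w)$.
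\end{lemma}

\begin{proof}
(a) Fix $r<r'$ and put $U=u_r-u_{r'}$. In the following counts $k$ is even. By \eqref{eq:values}, this pair of rows contributes
\[
\#\{4\le k<U\}+\#\{2\le k<-U\}
\]
factors to $e(w)$. To $\Delta(w)$ it contributes $\#\{2\le k<U\}$ factors if $U>0$, and $\#\{0\le k<-U\}$ factors if $U<0$. The difference is $0$ if $0<U<2$, and $-1$ otherwise. So the pairs contribute $\dinv(w)-\binom n2$ to the degree of $e(w)/\Delta(w)$. The barriers involving only $\xi_r$ contribute $\lceil(|a_r|-\eps)/2\rceil$. Twice this number is $|a_r|-\eps$ if $a_r\equiv\eps \bmod 2$, and one more otherwise. Adding up gives (a).

(b) Fix a root $\beta$. For each $w'\neq w$ in the support, choose a factor $\zeta_i-\zeta_i(w')$ or $z_i-z_i(w')$ whose value at $w$ is not divisible by $\beta$. This is possible unless $w'=\sigma_\beta w$, and in that case we choose a factor with value $\pm\beta$ at $w$. The product $P$ of these factors has coefficients in $\C[\xi]$, so $b(w)P(z(w),\zeta(w))=\langle b,P\rangle$ is a polynomial. Thus $b(w)$ has at most a simple pole along $\beta$, and it has none unless $\sigma_\beta w$ is in the support. By maximality, $\Delta(w)b(w)$ is a polynomial. It is divisible by $e(w)$ because $e(w)$ is prime to every root.
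\end{proof}

\subsection{A triangular basis}

Let $\gamma$ be a weak composition of $n$. It divides the labels into consecutive blocks. Call a state \emph{$\gamma$-standard} if the following holds whenever labels $i<i'$ of one block lie in rows $r$ and $r'$:
\[
a_r\equiv a_{r'} \bmod 2,\qquad\text{and either}\quad a_r>a_{r'},\quad\text{or}\quad a_r=a_{r'}\text{ and }r>r'.
\]
For levels of equal parity, the second condition says that the wall between $w$ and the state with $i,i'$ interchanged, $u_r-u_{r'}=a_r-a_{r'}$, separates $p_w$ from $p^*$. Every state is $(1^n)$-standard.

\begin{lemma}\label{walk}
For each $\gamma$-standard state $w$ there is an element $b_w\in\cB_{D(w)}$ with these properties.
\begin{enumerate}
\item[\textup{(i)}] $b_w(w)=\pm e(w)/\Delta(w)$. All other states in the support have smaller length than $w$, the same signs $\zeta_i$, and the same sum of levels.
\item[\textup{(ii)}] $s_ib_w=-b_w$ whenever $i$ and $i+1$ lie in one block.
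\item[\textup{(iii)}] If $w$ is not a parking function, then $\ev(b_w)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The starting element.} Let $\bar p$ be the average of the points $p_{gw}$ for $g\in S_\gamma$. The walls through $\bar p$ correspond to the pairs of labels in a common block, and each of them separates $p_w$ from $p^*$. The barriers that vanish at $\bar p$ are the $\beta-2c$ with $\beta(\bar p)=0$. Every other root or barrier has the same sign at $\bar p$ as at all the $p_{gw}$. Let $\Delta_0$ be the product of one root for each wall through $\bar p$, and put
\[
b=\Delta_0^{-1}\sum_{g\in S_\gamma}\sgn(g)\,v_{gw}.
\]
The polynomial $\Delta_0\langle b,P\rangle$ is antisymmetric under the reflections in these walls, so $b\in\cN$. By \eqref{eq:anti}, $b$ satisfies (ii).

Choose a generic point $p_0$ near $\bar p$ at which the roots through $\bar p$ have the same signs as at $p^*$, and the barriers through $\bar p$ are negative. To find one, increase $\tau$ by a small $\eta$ and move $\xi$ toward $\xi^*$ by about $\eta^2$. Then $e_{p_0}(gw)=1$ for all $g$, so $b\in\cB(p_0)$.

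The barriers with $\chi(p_0)<0\le\chi(p^*)$ are exactly the factors of $e(w)$. This is clear for barriers that do not vanish at $\bar p$. If $\beta-2c$ vanishes at $\bar p$ and is nonnegative at $p^*$, then $\beta(p^*)>0$. Hence $\beta(w)<0$, and the barrier is negative at $w$, as required.

\emph{The walk.} Move a point $p$ along the segment from $p_0$ to $p^*$. Before its end, the segment meets the zero sets of the roots and barriers one at a time. We change $b$ in two situations.
\begin{itemize}
\item When a barrier $\chi$ passes from negative to nonnegative, replace $b$ by $\chi b$.
\item When $p$ crosses a wall $\beta=0$, replace $b$ by $\beta^{-1}(b-\sigma_\beta b)$.
\end{itemize}
We claim that $b\in\cB(p)$ throughout. The first move supplies the only factor that any $e_p(w')$ can gain. The second preserves $\cN$, because $\langle\sigma_\beta b,P\rangle=\sigma_\beta\langle b,P\rangle$. It preserves the divisibility conditions too: at the moment of crossing $\sigma_\beta$ fixes $p$, so $\sigma_\beta(e_p(w'))=e_p(\sigma_\beta w')$. Let $b_w\in\cB$ be the final element.

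\emph{The properties.} At all times, each state $w'\ne w$ in the support is separated from $p$ by fewer walls than $w$ is. This holds at $p_0$. At a crossing, the count for $w$ rises by one and every other count rises by at most one, while the new count for $\sigma_\beta w'$ equals the old count for $w'$. So the statement persists. It also shows that $\sigma_\beta w$ is not in the support just before the crossing. The second move therefore simply divides the coefficient of $v_w$ by $\beta$, and (i) follows.

The first move raises degrees by $2$ and the second lowers them by at least $2$. Thus the term in $v_w$ always has the largest degree, and $\deg b_w=D(w)$ by Lemma \ref{lead}(a). Both moves commute with $H$, which gives (ii). If $w$ is not a parking function, then some critical barrier divides $e(w)$. We multiply by it only on reaching $p^*$, after all the crossings. This gives (iii).
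\end{proof}

\begin{proposition}\label{upper}
Choose an element $b_w$ as in Lemma \ref{walk} for every state $w$. The vectors $\ev(b_w)$, for parking functions $w$ with $D(w)\le k$, are linearly independent, and their span contains $F_k$. In particular $\dim F_k\le N_k$.
\end{proposition}

\begin{proof}
Independence follows from (i), since $e(w)$ is nonzero at $\xi^*$ for a parking function $w$.

Let $b\in\cB_k$, and let $w$ have maximal length in its support. By Lemma \ref{lead}, $b(w)=f\,b_w(w)$ for a polynomial $f$ with $2\deg f+D(w)\le k$. Subtracting $fb_w$ removes $w$ from the support and introduces only shorter states. Repeating this, we write $b$ as a $\C[\xi]$-combination of elements $b_w$ with $D(w)\le k$. By (iii), $\ev(\cB_k)$ lies in the stated span.

Finally, $e(w)=1$ when $a=0$. Hence $\prod_{r<r'}(\xi_r-\xi_{r'})^{-1}\sum_\ell\sgn(\ell)v_{(0,\ell)}$ lies in $\cB_0$, and it evaluates to a nonzero multiple of $\delta$. Lemma \ref{stable} now gives $F_k\subseteq\ev(\cB_k)$.
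\end{proof}

\section{The inequality $\dim F_k\ge N_k$}

In this section $\xi=\xi^*$. For a state $w$, let $\mu(w)\in\Z^n$ list the levels of the labels $1,\dots,n$. Let $Z_\mu$ be the set of parking functions with $\mu(w)=\mu$, and put $|\mu|=\sum|\mu_i|$.

\subsection{Reaching a given vector of levels}

Consider the hyperplanes $u_r-u_{r'}\in\Z$ and $u_r\in\frac12+\Z$ in $\mathbb R^n$. Each chamber contains exactly one vector $u(w)$, and adjacent chambers correspond to neighbors. Permuting the rows preserves this arrangement, commutes with $s_i$ and $\rho$, and acts simply transitively on the states with a given $\mu$. So the number of hyperplanes that strictly separate $u(w)$ from the origin depends only on $\mu=\mu(w)$. Call it $\lambda(\mu)$.

\begin{lemma}\label{gallery}
For each $\mu$ there is an element $T_\mu\in H_{\le|\mu|}$ such that
\[
T_\mu\delta=\sum_{w\in Z_\mu}C_wv_w+\big(\text{terms }v_{w'}\text{ with }\lambda(\mu(w'))<\lambda(\mu)\big),
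\]
and every $C_w$ is nonzero.
\end{lemma}

\begin{proof}
Join the origin by a segment to a generic point of a chamber with level vector $\mu$. The segment starts in a chamber with level vector $0$. It then crosses $\lambda(\mu)$ hyperplanes one at a time, and exactly $|\mu|$ of them are of the second kind. Let $T_\mu$ be the product of the corresponding generators $s_i,\Phi,\Psi$.

Expand $T_\mu v_{(0,\ell)}$ using \eqref{eq:action}. A term in which some $s_i$ leaves the state unchanged takes fewer than $\lambda(\mu)$ steps, so it ends at a smaller value of $\lambda$. The one remaining term follows a copy of the segment with its rows permuted. As $\ell$ varies, these copies end once at each state with level vector $\mu$. The region \eqref{eq:region} is convex and contains the origin. So if a copy ends at a parking function, it passes only through parking functions, and its coefficient is nonzero by Proposition \ref{model}.
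\end{proof}

\subsection{Interpolation on orderings}

Fix $n$ distinct real numbers, a positive weight $m_u$ for each number $u$, and real bounds $A,B$. An ordering $(u_1,\dots,u_n)$ of the numbers is \emph{admissible} if $u_1<A$, $u_n>B$, and $u_{r+1}<u_r+2$ for all $r$. Its dinv is the number of pairs $r<r'$ with $0<u_r-u_{r'}<2$. Let $\pos_u$ be the total weight of the numbers that precede $u$.

\begin{lemma}\label{interp}
The space of functions on the admissible orderings has a basis consisting of products of affine-linear functions of the $\pos_u$. The basis can be chosen so that, for every $k$, the number of products with $k$ factors equals the number of admissible orderings with dinv $k$.
\end{lemma}

\begin{proof}
Suppose that a finite set is split into pieces $Z_0,Z_1,\dots$, and that a function $f_j$ vanishes exactly on $Z_j$. Take functions that restrict to a basis on $Z_j$, and multiply them by $f_0\cdots f_{j-1}$. By triangularity, the resulting functions for all $j$ form a basis on the whole set. We use this in an induction on $n$, the case $n=1$ being trivial. Let $u$ be the largest number.

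\emph{Case 1: $u\ge B+2$.} Deleting $u$ from an admissible ordering leaves an admissible ordering. Conversely, $u$ can be inserted right after any $u'\in(u-2,u)$, and also at the start if $u<A$. If there are $M$ such places, the insertions increase dinv by $0,1,\dots,M-1$, once each.

Split the orderings into $M$ pieces according to what precedes $u$. The piece where $u$ follows $u'$ is the zero set of $\pos_u-\pos_{u'}-m_{u'}$. It is a copy of the smaller problem, with $m_{u'}$ replaced by $m_{u'}+m_u$. The piece where $u$ comes first is the zero set of $\pos_u$. It is a copy of the smaller problem with all positions shifted by $m_u$. Dinv does not depend on the weights, so the induction gives the right distribution.

\emph{Case 2: $u<B+2$.} Let $u^{(0)}>u^{(1)}>\cdots$ be the numbers that exceed $B$, and let $Z_j$ consist of the orderings that end in $u^{(j)}$. This piece is the set on which $\pos_{u^{(j)}}$ takes its largest possible value. It is a copy of the smaller problem with $B$ replaced by $u^{(j)}-2$. The last entry contributes exactly $j$ to dinv, since all $j$ larger numbers are less than $B+2<u^{(j)}+2$. Again the induction applies.
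\end{proof}

\subsection{Proof of Theorem \ref{main}}

The set $Z_\mu$ consists of the admissible orderings of the numbers $\mu_i+\frac{n+1-2i}{2n}$, with $A=-B=\eps+\frac12$. Give every number weight $1$. Then $z_i(w)=\mu_i+\xi^*_r$ is a nonconstant affine function of the position of the label $i$. So Lemma \ref{interp} provides polynomials $P(z)$ that form a basis of the functions on $Z_\mu$, with degrees distributed as dinv.

By Lemma \ref{gallery}, the vectors
\begin{equation}\label{eq:basis}
P(z)\,T_\mu\delta\in F_{|\mu|+2\deg P},
\end{equation}
for all $\mu$ and $P$, are linearly independent. Hence $\dim F_k\ge N_k$. Together with Proposition \ref{upper}, this shows that the vectors $\ev(b_w)$, for parking functions $w$ with $D(w)\le k$, form a basis of $F_k$. The vector $\ev(b_w)$ has eigenvalue $\sum a_r$ for $z_1+\dots+z_n$. Its image in $G_W$ therefore has bidegree
\[
\big(\area^+(w)+\dinv(w),\ \area^-(w)+\dinv(w)\big).
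\]

It remains to compare the coefficients of $X^\alpha Y^{\alpha'}$ in \eqref{eq:main}. Let $\gamma$ be the concatenation of $\alpha$ and $\alpha'$. Let $\Sigma$ be the set of $\gamma$-standard parking functions in which the labels at even levels are $1,\dots,|\alpha|$.

Standardize a labeled path by numbering first the rows of even level and then those of odd level. Within each group, follow the order of the labels, and break ties by taking higher levels first and then later rows first. This is a bijection from the labeled paths of content $X^\alpha Y^{\alpha'}$ onto $\Sigma$. It preserves dinv, because dinv compares labels only at levels of equal parity, and equal labels create no diagonal inversions.

On the algebraic side, the coefficient is the bigraded dimension of $\gr L'$. Here $L'\subseteq L$ consists of the vectors $v$ that are supported on states whose labels at even levels are $1,\dots,|\alpha|$, and that satisfy $s_iv=-v$ within each block of $\gamma$.

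For $w\in\Sigma$, choose $b_w$ using this $\gamma$. Then $\ev(b_w)\in L'$. Conversely, let $v\in L'$ be nonzero, and let $w$ have maximal length in its support. By \eqref{eq:action}, $v_w$ alone is never negated by $s_i$. So $s_iw$ is also in the support whenever $i$ and $i+1$ lie in one block, and the wall between $w$ and $s_iw$ separates $p_w$ from $p^*$. Thus $w\in\Sigma$, which proves $\dim L'\le|\Sigma|$. The vectors $\ev(b_w)$ for $w\in\Sigma$ therefore form a basis of $L'$ compatible with the filtration. The theorem follows. \qed

\section{The $q,t$-Catalan numbers}

The standardization above expands \eqref{eq:main} in fundamental quasisymmetric functions, as in type $A$. The coefficient of $s_{1^n}(Y)$ comes from the paths with all levels odd. Each such path contributes the one labeling that increases with the level and, within a level, with the row. For this labeling, dinv is the size of
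\[
I(a)=\{(r,r'):\ r<r',\ a_r-a_{r'}\in\{0,2\}\}.
\]
So the sign component of $G_{B_n}$ has Hilbert series \eqref{eq:cat}, which has $\binom{2n}n$ terms.

Let $A\subset R$ be the space of polynomials that alternate under $S_n$ and are odd in each pair $(x_r,y_r)$. Let $\fm$ be the space of $B_n$-invariants without constant term. The sign component of $DR_{B_n}$ is $A/\fm A$, and it surjects onto that of $G_{B_n}$. To prove Theorem \ref{catalan}, it is enough to show that $\dim A/\fm A\le\binom{2n}n$.

\subsection{Polynomials vanishing on the diagonals}

In this section $z_r=x_ry_r$ and $\Omega=(2\Z+1)^n$. A polynomial that is odd in each pair can be written uniquely as $f=\sum_{a\in\Omega}f_a(z)x^a$. Here $f_a$ is a polynomial divisible by $z^{a^-}=\prod_r z_r^{\max(-a_r,0)}$. Let $J\supseteq A$ be the space of such $f$ that vanish on every diagonal $(x_r,y_r)=(x_{r'},y_{r'})$. Put
\[
m_a=z^{a^-}\prod_{(r,r')\in I(a)}(z_r-z_{r'}),\qquad \len(a)=\frac12\sum_{r<r'}\big(|a_r-a_{r'}-1|-1\big).
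\]
The walls are now the hyperplanes $b_r-b_{r'}\in2\Z$. The length of $a$ counts the walls that strictly separate $a$ from a point $p$ with $1>p_1>\dots>p_n>0$. We say that $f$ \emph{leads at $a$} if $f=\pm m_ax^a$ plus terms of smaller length.

\begin{lemma}\label{cdiv}
If $a$ has maximal length in the support of $f\in J$, then $m_a$ divides $f_a$.
\end{lemma}

\begin{proof}
Let $(r,r')\in I(a)$, and let $a^{(k)}$ be obtained from $a$ by adding $2k$ to $a_r$ and subtracting $2k$ from $a_{r'}$. Vanishing on the diagonal gives $\sum_kf_{a^{(k)}}\equiv0$ modulo $z_r-z_{r'}$. So it is enough to show that $\len(a^{(k)})>\len(a)$ for $k\ne0$.

The term of the pair $(r,r')$ increases strictly. The two terms involving a third index contribute $|U|+|U'|=\max(|U+U'|,|U-U'|)$, where $U=a_r-a_j\pm1$, $U'=a_{r'}-a_j\pm1$ and $|U-U'|\le2$. Passing to $a^{(k)}$ fixes $U+U'$ and adds $4k$ to $U-U'$, so this contribution does not decrease.
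\end{proof}

\begin{lemma}\label{cwalk}
For each $a\in\Omega$ some $f\in J$ leads at $a$. If $a_1\ge3$, we can take $f=x_1g$, where $g$ is a polynomial that vanishes at $x_1=y_1=0$.
\end{lemma}

\begin{proof}
We use a commutative version of the walk in Lemma \ref{walk}. Fix a generic $p$ as above and generic numbers $\eta_1,\eta_2$. We require $p_r+\eta_2\in(-2,0)$ and $p_r+\eta_1\in(0,2)$ for all $r$, with one exception: if $a_1\ge3$, we require $p_1+\eta_1\in(2,4)$ instead. For $0\le\tau\le1$ put $p(\tau)=(1-\tau)a+\tau p$.

At time $\tau$, the pair $(r,r')$ is in the \emph{zone} of an even integer $k$ if
\[
|p_r(\tau)-p_{r'}(\tau)-k|<2\min(\tau,1-\tau).
\]
Let $\sigma$ be the operator that interchanges $z_r$ and $z_{r'}$ and reflects the exponent of $x$ in the wall $b_r-b_{r'}=k$. We maintain an element $f=\sum_{b\in\Omega}f_b(z)x^b$, with each $f_b$ a polynomial, that satisfies three conditions.
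\begin{enumerate}
\item[(1)] If $(r,r')$ is in a zone, then $z_r-z_{r'}$ divides $f+\sigma f$.
\item[(2)] If $\tau\ge\frac12$, then $f$ vanishes on every diagonal.
\item[(3)] $f_b$ is divisible by $z_r^{\nu}$, where $\nu=\sum_{j=1,2}\#\{k\text{ even}:\ b_r<k<p_r(\tau)+\tau\eta_j\}$.
\end{enumerate}
Condition (1) forces $f$ to vanish on the diagonal of that pair, since $\sigma$ acts trivially there. At $\tau=\frac12$ every pair is in a zone, so (2) follows from (1) at that moment.

Start with $f=x^a$, and make the following moves.
\begin{itemize}
\item When $(r,r')$ enters a zone, multiply by $z_r-z_{r'}$.
\item When $p_r(\tau)+\tau\eta_j$ rises past an even integer, multiply by $z_r$.
\item When $p(\tau)$ crosses a wall at a time $\tau>0$, replace $f$ by $(f+\sigma f)/(z_r-z_{r'})$.
\end{itemize}
Multiplication by a polynomial in $z$ preserves the conditions, and the first two moves supply the new ones. In the third move, $\sigma$ fixes $p(\tau)$, so it permutes the conditions, and $f+\sigma f$ satisfies all of them. The quotient is negated by $\sigma$, which gives (1) and (2) for the pair $(r,r')$. Division by $z_r-z_{r'}$ preserves (3). It also preserves the conditions for any other pair $(i,j)$, because $z_r-z_{r'}$ is nonzero and symmetric in $i,j$ modulo $z_i-z_j$.

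At $\tau=1$, condition (3) says that $z^{b^-}$ divides $f_b$, so $f\in J$. If $a_1\ge3$, it gives one more factor $z_1$ whenever $b_1\le1$. Hence $f=x_1g$ with $g$ as claimed.

The wall count in the proof of Lemma \ref{walk} applies unchanged. All terms other than $x^a$ have smaller length, and each crossing divides $f_a$ by $z_r-z_{r'}$. The second move contributes $z^{a^-}$ in total. It remains to count, for each pair, the zones that it enters without crossing their wall; each zone is entered at most once. If the wall of $k$ is not crossed, then its zone is entered exactly when the pair is in it at $\tau=\frac12$. Since $0<p_r-p_{r'}<1$ for $r<r'$, this happens exactly when $k=a_r-a_{r'}\in\{0,2\}$. Thus $f_a=\pm m_a$.
\end{proof}

\subsection{Proofs of Theorems \ref{catalan} and \ref{D5}}

Let $\Alt$ denote antisymmetrization over $S_n$. It maps $J$ onto $A$.

\begin{lemma}\label{koszul}
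Let $f\in J$ be equal to $x_rg$ or $y_rg$, where $g$ is a polynomial that vanishes at $x_r=y_r=0$. Then $\Alt f\in\fm A$.
\end{lemma}

\begin{proof}
We may assume that $f=x_1g$ and that $g$ alternates in the last $n-1$ pairs. Let $M\subset\C[x,y]$ be the span of the monomials of odd degree. Consider the Koszul complex $K_j=\C[x,y]\otimes\bigwedge^jM$, whose differential sends the generator $[m]$ to $m$. We view $K_j$ as the polynomials in $j+1$ points of the plane that are odd and alternating in the last $j$ points. Up to a scalar, the differential sets the first two points equal. So $g$ is a cycle in $K_{n-1}$.

Write each odd monomial of degree at least $3$ as $m=m'x+m''y$, and replace $[m]$ by the cycle $[m]-m'[x]-m''[y]$. The complex becomes the Koszul complex of $(x,y)$ tensored with the exterior algebra on these cycles. Its homology is that exterior algebra over $\C$, and setting $x=y=0$ is injective on it. Since $g$ vanishes at $x_1=y_1=0$, it is a boundary. This means that
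\[
g=\sum_j g_j(x_1,y_1)f_j\qquad\text{with }f_j\in A .
\]
By parity we may take each $g_j$ odd. Then $\Alt f$ is a scalar multiple of $\sum_j\big(\sum_rx_rg_j(x_r,y_r)\big)f_j$, which lies in $\fm A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{catalan}]
Let $N=\{f\in J:\Alt f\in\fm A\}$. By Lemma \ref{koszul}, $z_rJ\subseteq N$ for all $r$. We claim that if $a\in\Omega$ is not a path, then some element of $N$ leads at $a$. There are three cases.

If $a_1\ge3$, use Lemmas \ref{cwalk} and \ref{koszul}.

If $a_n\le-3$, apply the involution $x_r\leftrightarrow y_{n+1-r}$. It preserves $J$, $N$ and lengths, and it reduces this case to the previous one.

If $a_{r+1}\ge a_r+4$, take $f\in J$ leading at $s_ra$. We have $\len(s_ra)=\len(a)-1$, and $s_r$ changes any length by at most one. Also $s_r$ carries $m_{s_ra}$ to $\pm m_a$. Hence $f+s_rf$ leads at $a$, and it is killed by $\Alt$.

Choose one element leading at each $a\in\Omega$, taking it in $N$ when $a$ is not a path. By Lemma \ref{cdiv} and induction on length, these elements span $J$ over $\C[z]$. So $J/N\cong A/\fm A$ is spanned over $\C$ by the $\binom{2n}n$ elements indexed by paths.
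\end{proof}

\begin{proof}[Proof of Theorem \ref{D5}]
The sign component of $R$ for $D_5$ is $A\oplus A'$, where $A'$ consists of the alternating polynomials that are even in each pair. The $D_5$-invariants are spanned by the $B_5$-invariants and the symmetric polynomials that are odd in each pair. The latter have degree at least $5$. Nonzero elements of $A'$ have degree at least $0+2+2+2+4=10$. So in degrees below $15$, the image of $A$ in $DR_{D_5}$ is $A/\fm A$, and its Hilbert series there is given by \eqref{eq:cat}.

By Theorem \ref{main}, the image of $A$ in $G_{D_5}$ is given by the same sum, restricted to $a_1\le-1$ and $a_5\ge1$. The restriction omits $(1,-3,-1,1,3)$ and $(-3,-1,1,3,-1)$, whose weights are $q^7t^6$ and $q^6t^7$. So the sign component of $DR_{D_5}$ exceeds that of $G_{D_5}$ in dimension by at least two. The latter has dimension $\binom95+\binom85=182$, the number of paths whose levels are all even or all odd.
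\end{proof}

\section{Conclusion and future directions}

\subsection{A basis and a symmetry}

The image of $T_\mu$ in $R\rtimes B_n$ is a permutation times the monomial
\[
\mathbf m_\mu=\prod_i x_i^{\max(\mu_i,0)}y_i^{\max(-\mu_i,0)}.
\]
Passing to the associated graded in \eqref{eq:basis} gives the following.

\begin{corollary}
The ring $G_W$ has a basis of products of monomials $\mathbf m_\mu$ with factors $x_iy_i$ and $x_iy_i-x_jy_j$. The factors are those prescribed by the recursion in Lemma \ref{interp}.
\end{corollary}

The symmetry of \eqref{eq:main} in $q$ and $t$ is visible on the paths. Replace $a$ by $(-a_n,\dots,-a_1)$, and reverse both the sequence of labels and the order of the alphabet. This exchanges $\area^+$ with $\area^-$ and preserves dinv.

\subsection{Open problems}

Theorem \ref{catalan} treats only the case $m=1$ of the Fuss--Catalan conjectures of \cite{Stu,Obl}.

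\begin{problem}
Extend Theorems \ref{main} and \ref{catalan} to all $m$.
\end{problem}

Theorem \ref{main} concerns $G_W$. Outside the sign component in type $B$, we do not determine the kernel of $DR_W\to G_W$.

\begin{problem}
Describe this kernel, beginning with its sign component in type $D$.
\end{problem}

Our paths have double rises and valleys, just as Dyck paths do, so they can be decorated as in \cite{HRW,QW}.

\begin{problem}
Find rise and valley versions of Theorem \ref{main} that describe an analogue of $G_W$ with one further set of anticommuting variables.
\end{problem}

\appendix
\section{Proof of Lemma \ref{generic}}

The following standard relations are consequences of \eqref{eq:H}; see \cite{Gri,Web}.
\begin{gather*}
z_{i+1}s_i-s_iz_i=c(1+\zeta_i\zeta_{i+1}),\qquad s_iz_j=z_js_i\quad(j\ne i,i+1),\\
z_i\Phi=\Phi z_{i+1},\quad \zeta_i\Phi=\Phi\zeta_{i+1}\quad(i<n),\qquad z_n\Phi=\Phi(z_1+1),\quad\zeta_n\Phi=-\Phi\zeta_1,\\
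s_i\Phi=\Phi s_{i+1}\quad(i<n-1),\qquad s_{n-1}\Phi^2=\Phi^2s_1,\\
\Psi\Phi=z_1+\tfrac12-d\zeta_1,\qquad\Phi\Psi=z_n-\tfrac12+d\zeta_n .
\end{gather*}
The element $\Psi$ intertwines the $z_i$ and the $\zeta_i$ in the direction opposite to $\Phi$.

Let $\C[z,\zeta]$ act on $\C(\xi)$ through the weight of the state $(0,\mathrm{id})$, and induce to $H$. By the Poincar\'e--Birkhoff--Witt theorem, $H$ is free over $\C[z,\zeta]$, so the vector $v=1\otimes1$ is nonzero. Consider the sum of the weight spaces whose weights are $(z(w),\zeta(w))$ for some state $w$. Distinct states have distinct weights.

On this sum, $1\pm A_i$, $\theta^\pm$ and $\Phi$ are invertible. The intertwiner $\varphi_i=s_i+A_i$ carries the weight of $w$ to that of $s_iw$. The $\varphi_i$ satisfy the braid relations \cite{Gri}, as well as $\varphi_iA_i=-A_i\varphi_i$ and $\varphi_i^2=1-A_i^2$. Hence the operators
\[
\bar s_i=\varphi_i(1+A_i)^{-1},\qquad \bar\rho=\Phi\,(\theta^+)^{-1}
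\]
satisfy the Coxeter relations of $S_n$, together with $\bar s_i\bar\rho=\bar\rho\,\bar s_{i+1}$ for $i<n-1$ and $\bar s_{n-1}\bar\rho^{\,2}=\bar\rho^{\,2}\bar s_1$. For the last relation, note that $\bar\rho^{\,2}$ is $\Phi^2$ times a function that is symmetric in the indices $1$ and $2$.

These relations present the extended affine symmetric group, which acts simply transitively on states. So we may define $v_w=\bar gv$ for $w=g\cdot(0,\mathrm{id})$. The identities $s_i=\bar s_i(1+A_i)-A_i$, $\Phi=\bar\rho\,\theta^+$ and $\Psi\Phi=\theta^+\theta^-$ give \eqref{eq:action}. Every denominator there is a root, so the $S$-span of the $v_w$ is stable under $H$. \qed

\end{document}
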